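\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PGaL}{\mathrm{P\Gamma L}}

\begin{document}

\title[Scale and Weyl-transitivity for $4$-arc-transitive groups]{Scale and Weyl-transitivity for $4$-arc-transitive automorphism groups of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22D05, 20E08, 20E42, 05E18, 20B27.}
\keywords{totally disconnected locally compact groups, scale function, Weyl-transitivity, trees, arc-transitive graphs}


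\begin{abstract}
We prove that a closed group of automorphisms of a thick, locally finite tree that is transitive on arcs of length~$4$ is either discrete or transitive on arcs of every length. In the second case its type-preserving subgroup is Weyl-transitive, which determines its scale function. The number~$4$ is best possible. It follows that a connected, locally finite, $4$-arc-transitive graph of valency at least~$3$ is a tree or has finite vertex stabilizers. This removes the finiteness hypothesis from the theorem of Weiss: every connected, locally finite, $8$-arc-transitive graph of valency at least~$3$ is a tree.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Much can be computed in a totally disconnected, locally compact group once it is known to act Weyl-transitively on a building. Baumgartner, Parkinson and Ramagge determined its scale function and found tidy subgroups for all its elements~\cite{BPR}, and the same hypothesis underlies recent work on unitary representations~\cite{CLT,CT,HM}. Weyl-transitivity consists, however, of infinitely many conditions, one for each element of the Weyl group, and one would like to know whether finitely many of them imply the rest. The basic case is that of a tree, where the conditions express transitivity on arcs of each length. There the question is a classical one about graphs: for which~$k$ can a locally finite graph of valency at least~$3$ be $k$-arc-transitive without being a tree?

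For finite vertex stabilizers the answer is $k\le 5$ in valency~$3$, by Tutte~\cite{Tut}, and $k\le 7$ in general, by Weiss~\cite{Wei}. For infinite stabilizers there are answers under additional hypotheses on the number of ends~\cite{TW}, the growth~\cite{Sei}, the valency~\cite{ALM} or the local action~\cite{BM,Rad}. To our knowledge no general bound on~$k$ was known.

In this paper we settle the case of infinite stabilizers. A closed, non-discrete group of automorphisms of a tree that is transitive on arcs of length~$4$ is transitive on arcs of every length (Theorem~\ref{thm:main}). Hence the bound of Weiss holds for all locally finite graphs other than trees (Corollary~\ref{cor:Weiss}), and the scale function of every $4$-arc-transitive group is known (Corollary~\ref{cor:scale}). Like Tutte and Weiss, we take commutators of elements that fix the neighbourhood of an arc. Their arguments start from properties of finite stabilizers; ours starts from the existence of non-trivial elements that fix arbitrarily large balls. The main step, Theorem~\ref{thm:large}, is elementary. The classification of the finite $2$-transitive groups is used for the remaining step, in Section~\ref{sec:small}.

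\section{Arcs and the scale}\label{sec:scale}

Graphs are simple and undirected. A \emph{$k$-arc} is a sequence of vertices $(x_0,\dots,x_k)$ in which consecutive terms are adjacent and $x_{i-1}\ne x_{i+1}$ for $0<i<k$. A group of automorphisms is \emph{$k$-arc-transitive} if it is transitive on the set of $k$-arcs, and \emph{arc-transitive} if this holds for $k=1$. A graph is $k$-arc-transitive if its automorphism group is. The automorphism group of a connected, locally finite graph is totally disconnected and locally compact in the topology of pointwise convergence, and its vertex stabilizers are compact and open.

The \emph{scale} $s(g)$ of an element~$g$ of a totally disconnected, locally compact group is the least value of $|U:U\cap g^{-1}Ug|$ as $U$ runs over the compact, open subgroups. A subgroup attaining this value is \emph{tidy} for~$g$; see~\cite{Wil}. We recall M\"oller's criterion.

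\begin{lemma}[{\cite[Corollary~3.5]{Mol}}]\label{lem:Moller}
A compact, open subgroup $U$ is tidy for $g$ precisely when $|U:U\cap g^{-j}Ug^j|=|U:U\cap g^{-1}Ug|^j$ for every $j\geq 0$.
\end{lemma}

Throughout, $T$ is the regular tree of valency~$d$, where $3\le d<\infty$. It is a thick building of infinite dihedral type. Its chambers are the edges, and the two \emph{types} of vertices are the classes of its bipartition. We write $|g|$ for the translation length of an automorphism~$g$; it is~$0$ if $g$ fixes a vertex or inverts an edge. The next lemma collects known descriptions of Weyl-transitivity in this setting.

\begin{lemma}\label{lem:equiv}
Let $G$ be a closed, arc-transitive group of automorphisms of~$T$. The following are equivalent.
\begin{enumerate}
\item $G$ is $k$-arc-transitive for every~$k$.
\item The type-preserving subgroup of $G$ is Weyl-transitive.
\item $G$ is $2$-transitive on the ends of~$T$.
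\item $s(g)=(d-1)^{|g|}$ for all $g\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Weyl-transitivity means transitivity on the arcs of any given length whose first vertex has a given type. As $G$ is vertex-transitive, (1) and~(2) are equivalent. The equivalence of (1) and~(3) is \cite[Lemma~3.1.1]{BM}.

If $|g|=0$, then $g$ lies in a compact, open subgroup and $s(g)=1$. Let $|g|>0$, and let $U$ be the pointwise stabilizer of an edge on the axis of~$g$. Then $|U:U\cap g^{-j}Ug^j|$ is the size of a $U$-orbit on the $(d-1)^{j|g|}$ arcs of length $j|g|+1$ that extend this edge in one direction. By Lemma~\ref{lem:Moller}, (1) implies~(4); for type-preserving~$g$ this is a case of \cite[Theorem~4.7]{BPR}. Conversely, the index is at least $s(g^j)$. Since $G$ contains a translation, (4) implies~(1).
\end{proof}

We will combine our results with the following theorem.

\begin{theorem}[Weiss~\cite{Wei}]\label{thm:Weiss}
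If a group of automorphisms of a finite, connected graph of valency at least~$3$ is $k$-arc-transitive but not $(k+1)$-arc-transitive, then $k\le 7$ and $k\neq 6$.
\end{theorem}

\section{Framework for local actions}\label{sec:local}

In this section and the next two, $G$ is a closed, arc-transitive group of automorphisms of~$T$. We write $T(x)$ for the set of neighbours of a vertex~$x$, and $G_x^{[r]}$ for the pointwise stabilizer of the ball of radius~$r$ about~$x$. The pointwise stabilizer of an arc $\gamma=(x_0,\dots,x_j)$ is denoted by $G_\gamma$ or $G(x_0,\dots,x_j)$, and we put
\[
K(x_0,\dots,x_j):=G_{x_0}^{[1]}\cap\dots\cap G_{x_j}^{[1]}.
\]
The \emph{local action} of $G$ is the permutation group $L$ induced by $G_x$ on $T(x)$.

For a $1$-arc $(x,y)$ let $F(x,y):=T(y)\setminus\{x\}$. An element $g$, or a subgroup~$H$, of $G(x,y)$ induces on $F(x,y)$ a permutation $g|_{xy}$, or a permutation group $H|_{xy}$. Put
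\[
P(x,y):=G(x,y)|_{xy}.
\]
Each of these groups is a copy of a point stabilizer $P$ in~$L$, acting on the other $d-1$ points. Whenever we call a subgroup of $P$ transitive, we refer to this action. The identifications between the groups $P(x,y)$ given by elements of $G$ are unique up to inner automorphisms. A \emph{normal} subgroup $J$ of~$P$ therefore determines a normal subgroup $J(x,y)$ of $P(x,y)$ for every $1$-arc, and this assignment is $G$-equivariant.

\begin{definition}\label{def:critical}
For an arc $\gamma=(x_0,\dots,x_j)$ with $j\geq 1$, let $D_\gamma\le E_\gamma\le P_\gamma$ be the groups induced on $F(x_{j-1},x_j)$ by
\[
G_{x_0}^{[j]}\le K(x_0,\dots,x_{j-1})\le G_\gamma
\]
respectively. The \emph{critical length} $n(G)$ is the least $j\geq1$ such that $E_\gamma$ is intransitive for some $j$-arc~$\gamma$. If there is no such~$j$, then $n(G)=\infty$.
\end{definition}

Up to the critical length, an arc has no influence on the group induced at its end. This allows us to work with normal subgroups of the single group~$P$.

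\begin{lemma}\label{lem:normal}
Let $G$ be a closed, arc-transitive group of automorphisms of~$T$, and let $j$ be an integer with $1\le j\le n(G)$.
\begin{enumerate}
\item $G$ is $j$-arc-transitive, and $P_\gamma=P(x_{j-1},x_j)$ for every $j$-arc $\gamma=(x_0,\dots,x_j)$.
\item Suppose that a normal subgroup $H_\gamma$ of $G_\gamma$ is assigned $G$-equivariantly to each $j$-arc. Then there is a normal subgroup $J$ of $P$ such that $H_\gamma$ induces $J(x_{j-1},x_j)$ for every~$\gamma$. In particular, the groups $D_\gamma$ and $E_\gamma$ come from normal subgroups $D_j\le E_j$ of~$P$.
\item If $G$ is not discrete, then $D_j\ne 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (1) by induction on~$j$, the case $j=1$ being clear. Let $j\geq 2$. As $G$ is $(j-1)$-arc-transitive and $E_\beta$ is transitive for every $(j-1)$-arc~$\beta$, the group $G$ is $j$-arc-transitive. Taking $\beta=(x_j,\dots,x_1)$ shows that $K(x_2,\dots,x_j)$ is transitive on $F(x_2,x_1)$, which contains~$x_0$. Therefore
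\[
G(x_1,\dots,x_j)=K(x_2,\dots,x_j)\,G_\gamma .
\]
The first factor is trivial on $T(x_j)$. So $P_\gamma=P_{(x_1,\dots,x_j)}$, and the latter is $P(x_{j-1},x_j)$ by induction.

Part (2) follows from~(1). For (3), suppose that $D_j=1$. Then $G_x^{[j]}=G_x^{[j+1]}\le G_y^{[j]}$ whenever $x$ and $y$ are adjacent. Hence all the open subgroups $G_x^{[j]}$ coincide, so they are trivial.
\end{proof}

The lemma already disposes of many local actions.

\begin{corollary}\label{cor:quasiprimitive}
Let $G$ be a closed, non-discrete, arc-transitive group of automorphisms of~$T$. If every non-trivial normal subgroup of $P$ is transitive, then $n(G)=\infty$.
\end{corollary}
\begin{proof}
If $n=n(G)$ were finite, $E_n$ would be a non-trivial, intransitive, normal subgroup of~$P$.
\end{proof}

More precise results are known when $P$ is a non-abelian simple group \cite[Section~3.3]{BM} and when $L$ contains an alternating group of degree $d\geq6$~\cite{Rad}. For the case $d=3$ see~\cite{ALM}.

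\section{Non-existence of a large critical length}\label{sec:large}

In this section we show that the critical length of a non-discrete group is $1$, $2$ or~$\infty$. The idea is that a finite critical length forces the actions beyond different neighbours of a vertex to depend on each other. We first make this notion precise.

For a normal subgroup $J$ of $P$ and $g\in G_x^{[1]}$, put
\[
Z_J(g):=\{y\in T(x)\colon g|_{xy}\in J(x,y)\}.
\]
Then $Z_J(hgh^{-1})=hZ_J(g)$ for all $h\in G_x$. Arcs in this section are numbered towards the vertex under consideration. Given an arc $(x_j,\dots,x_1,x_0)$ with $j\ge1$, we write
\[
x:=x_0,\qquad F:=F(x_1,x_0),\qquad Y_j:=G_x^{[1]}\cap G(x_j,\dots,x_0).
\]
In particular $Y_1=G_x^{[1]}$.

\begin{definition}
Let $1\le j\le n(G)$. A normal subgroup $J$ of $P$ is \emph{$j$-linked} if, for every $g\in Y_j$, the set $Z_J(g)\cap F$ is either empty or equal to~$F$.
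\end{definition}

This does not depend on the choice of the arc, since $G$ is $j$-arc-transitive. The condition becomes weaker as $j$ increases. The following lemma provides a way to verify it.

\begin{lemma}\label{lem:commutator}
Let $1\le j\le n(G)$, let $J$ be a normal subgroup of~$P$, and let $H$ be a normal subgroup of $G(x_j,\dots,x_0)$. Suppose that
\[
(H\cap G_x^{[1]})|_{xy}\le J(x,y)\qquad\text{for all }y\in F.
\]
Then $Z_J(g)$ is $H$-invariant for every $g\in Y_j$. In particular, if $H$ is transitive on~$F$, then $J$ is $j$-linked.
\end{lemma}
\begin{proof}
Let $g\in Y_j$ and $h\in H$. Since $g$ normalizes $H$ and $h$ normalizes $G_x^{[1]}$, the commutator $g^{-1}hgh^{-1}$ lies in $H\cap G_x^{[1]}$. Hence $Z_J(g)$ and $Z_J(hgh^{-1})=hZ_J(g)$ have the same intersection with~$F$. The only other vertex of $T(x)$ is~$x_1$, and $h$ fixes it.
\end{proof}

Being $2$-linked is very restrictive, as a counting argument shows.

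\begin{lemma}\label{lem:count}
Suppose that $n(G)\geq 3$, and let $J$ be maximal among the intransitive normal subgroups of~$P$. If $J$ is $2$-linked, then $J=1$.
\end{lemma}
\begin{proof}
Let $m$ be the number of orbits of~$J$, so that $2\le m\le d-1$. By maximality, $P/J$ acts faithfully on the set of these orbits. Its subgroup $M:=E_2J/J$ acts transitively, because $n(G)\geq3$.

Fix a vertex $x$. Let $C$ be the image of $G_x^{[1]}$ in $\prod_{y\in T(x)}P(x,y)/J(x,y)$. For $y\in T(x)$, let $A_y$ be the image of $K(y,x)$; it is a normal subgroup of $C$ whose $y$-coordinate is trivial. The group $G_x$ acts on $C$ by conjugation, and $h\in G_x$ sends $A_y$ to $A_{hy}$.

Let $y'\ne y$. The projection of $A_y$ to the $y'$-coordinate has image~$M$, by the definition of $E_2$. This projection is injective, because $J$ is $2$-linked and $K(y,x)$ lies in the group $Y_2$ of any $2$-arc ending in $(y,x)$. It follows that $|A_y|=|M|$ and $A_y\cap A_{y'}=1$. So $A_y$ and $A_{y'}$ commute. Both of them project onto $M$ at any third coordinate, and there is one since $d\geq3$. Thus $M$ is abelian. As it acts faithfully and transitively on $m$ points, $|M|=m$.

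The groups $G_x^{[1]}$ and $G_y^{[1]}$ normalize each other, so $[G_x^{[1]},G_y^{[1]}]\le K(y,x)$. Hence $A_{hy'}\le A_yA_{y'}$ for every $h\in G_y^{[1]}$. Now $G_y^{[1]}$ is transitive on $T(x)\setminus\{y\}$, because $E_1$ is transitive. So the group $A_yA_{y'}$, of order~$m^2$, contains $d$ subgroups of order~$m$, any two of which intersect trivially. This gives
\[
d(m-1)\le m^2-1,
\]
that is, $m\geq d-1$. All orbits of $J$ are therefore singletons.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:large}
Let $G$ be a closed, non-discrete, arc-transitive group of automorphisms of~$T$. If $n(G)\geq 3$, then $n(G)=\infty$.
\end{theorem}
\begin{proof}
Suppose that $n:=n(G)$ satisfies $3\le n<\infty$, and put $D:=D_n$. By Lemma~\ref{lem:normal}, $D$ is a non-trivial normal subgroup of~$P$, contained in the intransitive normal subgroup~$E_n$. Let $\mathcal J$ be the non-empty set of those maximal intransitive normal subgroups of $P$ that contain~$D$, and let $J_*$ be their intersection. We will find a member of $\mathcal J$ that is $2$-linked. This contradicts Lemma~\ref{lem:count}.

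\smallskip
\emph{Step 1: the groups $I_j$.}
For each vertex $v$ define a normal subgroup of $G_v$ by
\[
Q_v:=\{g\in G_v^{[1]}\colon g|_{vy}\in J_*(v,y)\text{ for all }y\in T(v)\}.
\]
For $1\le j\le n$ and an arc $(x_j,\dots,x_0)$, put
\[
H_j:=Q_{x_j}\cap G(x_j,\dots,x_0).
\]
This is a normal subgroup of $G(x_j,\dots,x_0)$. By Lemma~\ref{lem:normal}(2), the group it induces on $F$ comes from a normal subgroup $I_j$ of~$P$.

We claim that $D\le I_j$. Extend the arc to $(x_n,\dots,x_j,\dots,x_0)$. The group $G_{x_n}^{[n]}$ fixes this arc and induces $D$ on~$F$, so it suffices to show that it lies in $Q_{x_j}$. It fixes every $y\in T(x_j)$, since $y$ is at distance at most $n$ from~$x_n$. If this distance is less than~$n$, then it acts trivially on $F(x_j,y)$. If it equals~$n$, then it induces $D(x_j,y)\le J_*(x_j,y)$. The claim follows.

Now let $1\le j<n$ and suppose that $I_{j+1}$ is intransitive. By the claim, $I_{j+1}\le J$ for some $J\in\mathcal J$. For $y\in F$ we have
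\[
H_j\cap G_x^{[1]}\le Q_{x_j}\cap G(x_j,\dots,x_0,y),
\]
and the group on the right induces $I_{j+1}(x,y)$ on $F(x,y)$. So Lemma~\ref{lem:commutator} applies to $H_j$ and~$J$, for every $j$-arc. We have shown:
\begin{itemize}
\item[($*$)] if $1\le j<n$ and $I_{j+1}$ is intransitive, then there is $J\in\mathcal J$ such that, for every $j$-arc and every $g\in Y_j$, the set $Z_J(g)$ is $H_j$-invariant.
\end{itemize}

\smallskip
\emph{Step 2: $I_2$ is transitive.}
Suppose not, and apply ($*$) with $j=1$. Here $Y_1=G_x^{[1]}$ and $H_1=Q_{x_1}$, and $x_1$ may be any neighbour of~$x$. So for each $g\in G_x^{[1]}$ the set $Z_J(g)$ is invariant under the normal subgroup $\langle Q_y\colon y\in T(x)\rangle$ of~$G_x$. This subgroup acts non-trivially on $T(x)$, because $I_1\geq D\neq1$. Since $E_1$ is transitive, $L$ is $2$-transitive, so the subgroup is transitive on $T(x)$. Hence $Z_J(g)$ is empty or equal to $T(x)$.

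Every $g\in K(x_1,x)$ has $x_1\in Z_J(g)$, and thus $Z_J(g)=T(x)$. This says that $E_2\le J$, which is impossible because $E_2$ is transitive.

\smallskip
\emph{Step 3: some member of $\mathcal J$ is $(n-1)$-linked.}
Choose $J\in\mathcal J$ containing $E_n$. The group $H:=K(x_{n-1},\dots,x_1)$ is normal in $G(x_{n-1},\dots,x_0)$ and induces the transitive group $E_{n-1}$ on~$F$. Its intersection with $G_x^{[1]}$ is $K(x_{n-1},\dots,x_0)$, which induces $E_n(x,y)$ on $F(x,y)$ for every $y\in F$. By Lemma~\ref{lem:commutator}, $J$ is $(n-1)$-linked.

\smallskip
\emph{Step 4: some member of $\mathcal J$ is $2$-linked.}
Let $k\geq2$ be minimal such that some $J\in\mathcal J$ is $k$-linked. By Step~3, $k\le n-1$. Suppose that $k\geq3$.

If $2\le j<k$ and $I_j$ is transitive, then $I_{j+1}$ is transitive; for otherwise ($*$) would provide a $j$-linked member of $\mathcal J$. Starting from Step~2, we conclude that $I_{k-1}$ is transitive. We apply this to the \emph{reversed} arc $(x_0,\dots,x_{k-1})$. It says that $Q_x\cap Y_{k-1}$ is transitive on $F(x_{k-2},x_{k-1})$, which contains~$x_k$. So every $g\in Y_{k-1}$ can be written as
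\[
g=qg'\qquad\text{with }q\in Q_x\text{ and }g'\in Y_k.
\]
As $J_*\le J$, we have $Z_J(g)=Z_J(g')$. Therefore $J$ is $(k-1)$-linked, contrary to the choice of~$k$. Thus $k=2$, which is the contradiction we were seeking.
\end{proof}

\begin{remark}
No classification theorem has been used so far. Spelled out, Theorem~\ref{thm:large} says the following. If $G$ is closed, non-discrete and arc-transitive, and $G_x^{[1]}\cap G_y^{[1]}$ is transitive on $F(y,z)$ for all $2$-arcs $(x,y,z)$, then $G$ is $k$-arc-transitive for every~$k$.
\end{remark}

\section{Non-existence of a small critical length}\label{sec:small}

The aim of this section is to exclude the critical lengths $1$ and~$2$ for non-discrete, $4$-arc-transitive groups. Corollary~\ref{cor:quasiprimitive} restricts the local actions that need to be considered. They can be read off from the classification of the finite $2$-transitive groups; see~\cite{Cam} or \cite[Section~7.7]{DM}.

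\begin{lemma}\label{lem:list}
Let $L$ be a finite $2$-transitive group. Suppose that a point stabilizer $P$ has a non-trivial normal subgroup that is intransitive on the remaining points. Then one of the following holds.
\begin{enumerate}
\item $L$ has a regular, elementary abelian, normal subgroup.
\item $L$ has socle $\PSL_m(q)$ with $m\geq3$, acting on the points of a projective space.
\item $L$ has socle $\PSU_3(q)$ with $q\geq3$, ${}^2B_2(q)$ with $q\geq8$, or ${}^2G_2(q)$ with $q\geq27$, of degree $q^3+1$, $q^2+1$ or $q^3+1$ respectively.
\item $L=\PGaL_2(8)$, of degree $28$.
\end{enumerate}
\end{lemma}
\begin{proof}
In every other case of the classification, $P$ has a unique minimal normal subgroup, and it is transitive. For socle $\PSL_2(q)$ of degree $q+1$ it is the group of translations. For socle $A_d$ of degree $d\geq6$ it is $A_{d-1}$, and for $\mathrm{Sp}_{2m}(2)$ with $m\geq3$ it is $\Omega^{\pm}_{2m}(2)$. The cases left have the socles
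\[
\PSL_2(11),\ M_{11},\ M_{11},\ M_{12},\ A_7,\ M_{22},\ M_{23},\ M_{24},\ \mathit{HS},\ \mathit{Co}_3
\]
and the degrees $11$, $11$, $12$, $12$, $15$, $22$, $23$, $24$, $176$, $276$. The minimal normal subgroup of $P$ is then, in the same order,
\[
A_5,\ A_6,\ \PSL_2(11),\ M_{11},\ \PSL_3(2),\ \PSL_3(4),\ M_{22},\ M_{23},\ \PSU_3(5),\ \mathit{McL}.\qedhere
\]
\end{proof}

For the next two lemmas, assume that $G$ is $4$-arc-transitive and that $n:=n(G)\le2$. Let $\Omega(x,y)$ be the set of orbits of $E_n(x,y)$ on $F(x,y)$, and let $\omega$ be its size. Then $\omega>1$, and $\omega$ divides $d-1$. Fix a $3$-arc $\gamma=(x_0,x_1,x_2,x_3)$. By $4$-arc-transitivity,
\begin{equation}\label{eq:transitive}
G_\gamma\text{ is transitive on }\Omega(x_2,x_3).
\end{equation}
We deal with the affine case first.

\begin{lemma}\label{lem:affine}
Under these assumptions, $L$ has no regular, elementary abelian, normal subgroup.
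\end{lemma}
\begin{proof}
Suppose that $V$ is such a subgroup. Then $|V|=d$, and $V$ is the unique minimal normal subgroup of~$L$. Put $x:=x_2$. Let $\overline G$ be the group induced by $G_x$ on the disjoint union
\[
\widehat\Omega:=\bigsqcup_{y\in T(x)}\Omega(x,y).
\]
Let $Q$ be the image of $G_x^{[1]}$, so that $\overline G/Q=L$. Let $C$ be the centralizer of $Q$ in~$\overline G$, and let $Z:=C\cap Q$.

We claim that the image of $C$ in $L$ contains~$V$, and that $|Z|$ divides~$\omega$. If $n=1$, then $Q=1$ and this is clear. Let $n=2$. For $y\in T(x)$ we have $[G_x^{[1]},G_y^{[1]}]\le K(y,x)$, and $K(y,x)$ acts trivially on $\widehat\Omega$. So $C$ contains the image of $G_y^{[1]}$, which acts non-trivially on $T(x)$ because $E_1$ is transitive. The image of $C$ in $L$ is thus a non-trivial normal subgroup, and it contains~$V$. Moreover $Q$ is transitive on each $\Omega(x,y)$. So $QC$ is transitive on $\widehat\Omega$ and centralizes~$Z$. It follows that $Z$ is semiregular. Since $Z$ preserves $\Omega(x,y)$, the claim is proved.

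The preimage of $V$ in $C$ is a normal subgroup of $\overline G$ and a central extension of $V$ by~$Z$. The orders of $V$ and $Z$ are coprime, so this preimage is $Z\times\widehat V$ for a unique subgroup $\widehat V$. The group $\widehat V$ is normal in $\overline G$ and regular on $T(x)$.

Let $\tau$ be the element of $\widehat V$ that sends $x_1$ to~$x_3$. As $\tau$ is unique, it commutes with the image of~$G_\gamma$. Now $G_\gamma$ fixes the element of $\Omega(x_2,x_1)$ that contains~$x_0$. It therefore fixes the image of this element under~$\tau$, which lies in $\Omega(x_2,x_3)$. This contradicts~\eqref{eq:transitive}.
\end{proof}

The remaining cases will be treated by comparing $P$ with a two-point stabilizer $R$ in~$L$. A \emph{section} of a group is a quotient of one of its subgroups.

\begin{lemma}\label{lem:section}
Under the same assumptions, let $X$ be the group induced by $P$ on the orbits of~$E_n$. Then $X$ has a transitive subgroup $Y$ such that $|X:Y|$ divides $\omega$ and $Y$ is isomorphic to a section of $R\times R$.
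\end{lemma}
\begin{proof}
Consider the $(n+1)$-arc $\delta=(x_{2-n},\dots,x_3)$ and the $n$-arc $\delta'=(x_{3-n},\dots,x_3)$. Let $Y$ be the group induced by $G_\delta$ on $\Omega(x_2,x_3)$. It is transitive by~\eqref{eq:transitive}.

By Lemma~\ref{lem:normal}, $G_{\delta'}$ induces the whole of $P$ at both ends of~$\delta'$. Its normal subgroup $K:=K(x_{4-n},\dots,x_3)$ induces $E_n$ on the set $F(x_{4-n},x_{3-n})$, which contains $x_{2-n}$. So $G_\delta K$ has index $\omega$ in $G_{\delta'}$. Since $K$ is trivial on $T(x_3)$, the index $|X:Y|$ divides~$\omega$.

The normal subgroup $K(x_{3-n},\dots,x_2)$ of $G_\delta$ acts trivially on $\Omega(x_2,x_3)$. The quotient of $G_\delta$ by this subgroup embeds in $R^n$, because $x_{3-n},\dots,x_2$ are interior vertices of~$\delta$.
\end{proof}

\begin{prop}\label{prop:small}
Let $G$ be a closed, non-discrete, $4$-arc-transitive group of automorphisms of~$T$. Then $n(G)\geq3$.
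\end{prop}
\begin{proof}
Suppose that $n=n(G)\le2$. By Lemma~\ref{lem:normal}, $E_n$ is a non-trivial, intransitive, normal subgroup of~$P$. So $L$ appears in Lemma~\ref{lem:list}, and case~(1) is excluded by Lemma~\ref{lem:affine}. Take $X$ and $Y$ as in Lemma~\ref{lem:section}. In cases (2) and~(3), let $p$ be the prime dividing~$q$.

\smallskip
\emph{Case} (2). The group $P$ fixes a point of a projective space. Its unique minimal normal subgroup is the group of elations with this centre, whose orbits are the lines through the point with the point removed. Furthermore $P$ is $2$-transitive on the set of these lines. Hence the orbits of $E_n$ correspond to the lines. It follows that $\omega=(q^{m-1}-1)/(q-1)$ is prime to~$p$, and that $\PSL_{m-1}(q)\le X\le\PGaL_{m-1}(q)$.

Since $|X:Y|$ is prime to~$p$, the group $Y$ contains a Sylow $p$-subgroup of $\PSL_{m-1}(q)$, and thus all elations with some given centre. Being transitive, $Y$ contains all elations. So $\PSL_{m-1}(q)\le Y$, and this group is a section of $R\times R$.

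If $\PSL_{m-1}(q)$ is simple, this is impossible, because the only non-abelian composition factor that $R$ can have is the smaller group $\PSL_{m-2}(q)$. If $(m,q)=(3,2)$, then $R$ has order~$4$ while $\PSL_2(2)$ has order~$6$. If $(m,q)=(3,3)$, then $R$ lies in a Borel subgroup of $\mathrm{SL}_3(3)$ and is supersoluble, while $\PSL_2(3)\cong A_4$ is not.

\smallskip
\emph{Case} (3). We use the following standard facts about these groups. We have $P=U\rtimes R$, where $U$ is a regular $p$-group. The group $R$ is metacyclic, hence supersoluble. The intersection $S$ of $R$ with the socle of $L$ is a normal $p'$-subgroup of~$R$. It acts irreducibly and non-trivially on the Frattini quotient $M:=U/\Phi(U)$. Finally $M$ has order $q^2$ in the unitary case and $q$ in the other two, so its order is not prime.

Identify with $U$ the set on which $P$ acts, so that $R$ is the stabilizer of~$1$. The orbits of $E_n$ form a system of blocks, so they are the cosets of a proper, $R$-invariant subgroup $U_0$ of~$U$. The image of $U_0$ in $M$ is a proper $S$-submodule. Therefore $U_0\le\Phi(U)$, and $X$ maps onto the soluble affine group $M\rtimes\overline R$ that $P$ induces on~$M$. The image $\overline Y$ of $Y$ is transitive on~$M$, is supersoluble, and has index a power of~$p$.

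It follows that $\overline Y$ contains a Hall $p'$-subgroup of $M\rtimes\overline R$. After conjugating, we may assume that it contains the image $\overline S$ of~$S$. By irreducibility, $\overline Y\cap M$ is $M$ or~$1$. In the first case $M$ is a minimal normal subgroup of the supersoluble group~$\overline Y$, although its order is not prime. In the second case $\overline S=\overline Y\cap M\overline S$ is normal in~$\overline Y$. Then $\overline Y$ fixes the unique fixed point of $\overline S$ on~$M$, although it is transitive. Both cases are impossible.

\smallskip
\emph{Case} (4). Here $R$ has order~$2$, so $Y$ is a $2$-group. It cannot be transitive on $\omega$ points, since $\omega>1$ divides~$27$.
\end{proof}

\section{Characterisation of Weyl-transitivity by $4$-arcs}\label{sec:main}

Combining the last two sections gives the announced result.

\begin{theorem}\label{thm:main}
Let $G$ be a closed, $4$-arc-transitive group of automorphisms of a regular tree of finite valency at least~$3$. Then exactly one of the following holds.
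\begin{enumerate}
\item $G$ is discrete.
\item $G$ is $k$-arc-transitive for every~$k$; equivalently, its type-preserving subgroup is Weyl-transitive.
\end{enumerate}
In the second case $n(G)=\infty$.
\end{theorem}
\begin{proof}
A discrete group has finite vertex stabilizers, so it does not satisfy~(2). If $G$ is not discrete, then $n(G)\geq3$ by Proposition~\ref{prop:small}, and hence $n(G)=\infty$ by Theorem~\ref{thm:large}. Now (2) follows from Lemmas~\ref{lem:normal}(1) and~\ref{lem:equiv}.
\end{proof}

Transitivity on $3$-arcs would not be enough, as the following subgroups of the universal groups of Burger and Mozes~\cite{BM} show.

\begin{example}\label{ex:sharp}
Let $d$ be a prime power such that $\mathbb F_d^\times$ has a proper, non-trivial subgroup~$C$; for instance $d=5$ and $C=\{\pm1\}$. Colour the edges of $T$ by elements of $\mathbb F_d$ so that each colour occurs once at each vertex. An automorphism $g$ induces a permutation of the colours at every vertex~$x$. Consider the automorphisms for which each of these permutations is affine, of the form $t\mapsto\lambda(g,x)t+b$. Working outwards from an edge, one sees that the image of one $1$-arc and the function $x\mapsto\lambda(g,x)$ can be prescribed arbitrarily, and that they determine~$g$.

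Let $G$ consist of those $g$ for which the coset $\lambda(g,x)C$ depends only on the type of~$x$. As $\lambda(gh,x)=\lambda(g,hx)\lambda(h,x)$, this is a group, and it is closed. It is not discrete, because $C\neq1$. It is $3$-arc-transitive, because the multipliers at the two interior vertices of a $3$-arc can be chosen independently. If $g\in G$ fixes a $3$-arc $(x_0,x_1,x_2,x_3)$, then $\lambda(g,x_1)=1$ and so $\lambda(g,x_3)\in C$. Hence $G$ is not $4$-arc-transitive.
\end{example}

\section{Applications}\label{sec:apply}

Our first application concerns arbitrary graphs.

\begin{corollary}\label{cor:graphs}
Let $G$ be a $4$-arc-transitive group of automorphisms of a connected, locally finite graph~$\Gamma$ of valency at least~$3$. If $\Gamma$ is not a tree, then the vertex stabilizers in $G$ are finite.
\end{corollary}
\begin{proof}
We may replace $G$ by its closure. Let $T$ be the universal cover of~$\Gamma$, and let $\widetilde G$ be the group of all lifts of elements of~$G$. Each vertex stabilizer in $\widetilde G$ is isomorphic as a topological group to one in~$G$. It is therefore compact, and $\widetilde G$ is closed. By unique lifting of arcs, $\widetilde G$ is $k$-arc-transitive if and only if $G$ is.

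Since $\Gamma$ contains a cycle, of length $k$ say, it has a $k$-arc whose ends coincide. It also has one whose ends differ, because the valency is at least~$3$. So $\widetilde G$ is not $k$-arc-transitive, and it is discrete by Theorem~\ref{thm:main}.
\end{proof}

We deduce that Theorem~\ref{thm:Weiss} needs no finiteness assumption beyond local finiteness.

\begin{corollary}\label{cor:Weiss}
If a group of automorphisms of a connected, locally finite graph of valency at least~$3$ is $k$-arc-transitive but not $(k+1)$-arc-transitive, then $k\le7$ and $k\ne6$. Every connected, locally finite, $8$-arc-transitive graph of valency at least~$3$ is a tree.
\end{corollary}
\begin{proof}
We may assume that $k\geq4$. Passing to the closure and then to the universal cover, we may assume that the group $G$ is closed in $\Aut(T)$. It is discrete by Theorem~\ref{thm:main}. So it is finitely generated and virtually free, and in particular residually finite. Choose a normal subgroup $N$ of finite index whose non-trivial elements move every vertex by at least~$3$. Then $N\backslash T$ is a finite graph of the same valency, on which $G$ is $k$-arc-transitive but not $(k+1)$-arc-transitive. Theorem~\ref{thm:Weiss} gives the first statement.

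It follows that an $8$-arc-transitive graph is $k$-arc-transitive for every~$k$. As in the previous proof, it then has no cycles.
\end{proof}

The bound is attained by the incidence graph of the generalised hexagon of $G_2(3)$, which is $7$-arc-transitive.

Next we determine the scale function. A group is \emph{uniscalar} if all its elements have scale~$1$.

\begin{corollary}\label{cor:scale}
Let $G$ be a closed, $4$-arc-transitive group of automorphisms of a connected graph $\Gamma$ of finite valency $d\geq3$. Then either $G$ is discrete, or $\Gamma$ is a tree and $s(g)=(d-1)^{|g|}$ for all $g\in G$. In the second case, the pointwise stabilizer of any edge on the axis of a translation is tidy for that translation. In particular, $G$ is uniscalar if and only if it is discrete.
\end{corollary}
\begin{proof}
If $G$ is not discrete, then $\Gamma$ is a tree by Corollary~\ref{cor:graphs}. Apply Theorem~\ref{thm:main}, together with Lemma~\ref{lem:equiv} and its proof.
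\end{proof}

In the second case $G$ is $2$-transitive on the ends of the tree, so it is also of type~I by the theorem of Houdayer and Morando~\cite{HM}.

Caprace and Radu~\cite{CR} studied limits of such groups in the Chabauty space of closed subgroups of $\Aut(T)$. Our results show that, for vertex-transitive groups, the property also survives small perturbations.

\begin{corollary}
The closed subgroups of $\Aut(T)$ that are transitive on vertices and $2$-transitive on ends form an open and closed subset of the Chabauty space.
\end{corollary}
\begin{proof}
These are the closed groups that are $k$-arc-transitive for every~$k$, by \cite[Lemma~3.1.1]{BM}. By Corollary~\ref{cor:Weiss} they are the closed, $8$-arc-transitive groups. A group is $8$-arc-transitive if and only if it can map a given $8$-arc, starting at $x$ say, to each of the finitely many $8$-arcs starting at $x$ or at a neighbour of~$x$. Each of these conditions requires the group to meet a certain compact, open subset of $\Aut(T)$. Such a condition is both open and closed.
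\end{proof}

Finally, the conclusion $n(G)=\infty$ is new information even for groups already known to be $2$-transitive on ends. It amounts to a Moufang condition.

\begin{corollary}
Let $G$ be a closed subgroup of $\Aut(T)$ that is transitive on vertices and $2$-transitive on ends, and let $(x_0,x_1,x_2,\dots)$ be a ray. Then $\bigcap_{i\geq1}G_{x_i}^{[1]}$ is transitive on the apartments that contain this ray.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, each of the compact groups $K(x_j,\dots,x_1)$ is transitive on $F(x_1,x_0)$. Hence so is their intersection. Applying this to successive extensions of the ray, we can match two given apartments on arbitrarily long segments beyond~$x_0$. Compactness gives an element that matches them entirely.
\end{proof}

We have not treated groups that preserve the types of vertices. The proof of Theorem~\ref{thm:large} uses that the same group $P$ occurs at every vertex, most visibly in the count in Lemma~\ref{lem:count}. For finite stabilizers, van Bon and Stellmacher~\cite{vBS} showed that a thick, locally $k$-arc-transitive graph has $k\le9$. We expect this bound to extend to infinite stabilizers as well, for graphs other than trees. It would then be natural to ask whether, on any thick, locally finite building, a closed group is Weyl-transitive as soon as it is transitive on pairs of chambers at each Weyl distance of length up to some absolute constant.

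\end{document}
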